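\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{C}\textup{P}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\id}{\textup{id}}
\newcommand{\Fl}{\textup{Fl}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Isolated fixed points in $\CP^d$]
{Isolated fixed points of Hamiltonian diffeomorphisms of $\CP^d$
with finitely many periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

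\begin{abstract}
By a theorem of Ginzburg-Gürel, reproved by Allais, a fixed point of a
Hamiltonian diffeomorphism of $\CP^d$ forces infinitely many periodic points
if it is isolated as an invariant set and its iterates are homologically
visible. We show that visibility cannot be dropped, by constructing a
$C^\infty$ autonomous counterexample for every $d\geq57$. When visibility
holds, we weaken isolation to the absence of invariant continua and extend the
theorem to a class of manifolds containing all complex Grassmannians.
\end{abstract}
\maketitle

\section{Introduction}

A fixed point $x$ of a homeomorphism is \emph{isolated as an invariant set}
when some neighborhood of $x$ contains no complete orbit other than $\{x\}$.
For a Hamiltonian diffeomorphism, an isolated fixed point with nonzero local
Floer homology is called \emph{homologically visible}. Ginzburg-Gürel
\cite[Theorem~4.1]{GG18} proved that a Hamiltonian diffeomorphism of $\CP^d$
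has infinitely many periodic points as soon as one of its fixed points is
isolated as an invariant set and visible for every iterate. Allais
\cite[Theorem~1.1]{All20} gave a second proof, with generating functions.
Hyperbolic points had been treated in \cite{GG14}, and
Çineli-Seyfaddini-Tanny \cite{CST} obtained a related result for heavy
invariant sets.

On $\CP^1$, visibility is superfluous. If there are finitely many periodic
points, there are exactly two by Franks \cite{Fra96}, and neither is isolated
as an invariant set by Le~Calvez-Yoccoz \cite{LCY97}. One may therefore hope to
remove this hypothesis in every dimension. Our main result is that this is
impossible.

\begin{thm}\label{thm:main}
Let $d\geq57$ and $k\geq1$. There is a $C^\infty$ autonomous Hamiltonian on
$\CP^d$ whose time-one map has exactly $d+1+k$ periodic points. All of them
are fixed, and $k$ of them are isolated as invariant sets.
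\end{thm}

We have not optimized the bound on $d$, and we leave the range $2\leq d\leq56$
open. The alternative ``$d+1$ or infinitely many periodic points'' of
Hofer-Zehnder \cite[p.~263]{HZ94}, read literally, fails for these maps. This
is consistent with Shelukhin's homological version \cite{She22}, which shows
that the extra points are invisible.

For visible points, the theorem of Ginzburg-Gürel can be strengthened. Let
$\K$ be $\Z$ or a field. A closed symplectic manifold $(M,\omega)$ is
\emph{strictly monotone} if $[\omega]$ and $c_1$ are nonzero and positively
proportional on $\pi_2(M)$. Its quantum cohomology is then $H^*(M;\K)[q]$,
where $q$ records spheres of minimal positive area.

\begin{thm}\label{thm:continuum}
Let $M$ be closed and strictly monotone, and assume that $q=\sum_ia_i*b_i$ for
some classes $a_i,b_i\in H^{>0}(M;\K)$. Let $\varphi$ be a Hamiltonian
diffeomorphism of $M$ with finitely many periodic points. Let $x$ be a fixed
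point with contractible orbit, all of whose iterates are visible over $\K$.
Then every sufficiently small closed ball $B$ centered at $x$ contains a
compact connected invariant set that contains $x$ and meets $\partial B$.
\end{thm}

The relation holds in every complex Grassmannian, in particular in $\CP^d$:
the top Chern classes of the dual tautological bundle and of the quotient
bundle have product $q$ \cite[Chapter~11]{MS12}. A relation $a*b=q$ was already
used in \cite[Theorem~1.1]{GG14}, together with a lower bound on the minimal
Chern number which the authors expected to be unnecessary.
Theorem~\ref{thm:continuum} needs no such bound.

\begin{cor}\label{cor:hyperbolic}
On any complex Grassmannian, a Hamiltonian diffeomorphism with a hyperbolic
fixed point has infinitely many periodic points.
\end{cor}

A \emph{pseudo-rotation} of $\CP^d$ is a Hamiltonian diffeomorphism with
exactly $d+1$ periodic points. For these we get an analogue of the hedgehogs
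of Pérez-Marco \cite{PM97}.

\begin{cor}\label{cor:pseudorotation}
Each fixed point of a pseudo-rotation of $\CP^d$ is joined to the boundary of
every small ball around it by an invariant continuum inside that ball.
\end{cor}

To prove Theorem~\ref{thm:main}, we insert a plug with a mirror symmetry, in
the tradition of Wilson \cite{Wil66} (see also \cite{Gin98}), into a linear
flow on the open torus orbit of $\CP^d$. The difficulty is that no periodic
orbit may appear on \emph{any} energy level. If the plug does not depend on the
transverse momenta $I$, this is automatic, but equilibria then come in
families. Removing them for $I\neq0$ makes the problem nonlinear. A normal form
with counterterm, in the spirit of Moser \cite{Mos67}, reduces the obstruction
to one function of $I$ and of the energy $E$. This function need not be smooth
at $(I,E)=0$, so it cannot simply be subtracted. We cancel its singular part
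inside the plug, where a flat potential $V_*(\xi)$ turns singular functions of
$E$ into smooth functions of $\xi$.

\subsection*{Organization of the paper}
Section~\ref{se:plug} introduces the plug, and Section~\ref{se:transition}
estimates its transition maps. Section~\ref{se:normal} contains the normal
form. Theorem~\ref{thm:main} is proved in Section~\ref{se:proof}.
Section~\ref{se:crossing}, which is independent of the others, proves
Theorem~\ref{thm:continuum} and its corollaries.

\section{A degenerate plug}\label{se:plug}

\subsection{The model}
Let $m:=d-1\geq56$. Fix $\alpha\in\R^m$ such that
\begin{equation}\label{eq:alpha}
\sum_{l\in\Z^m\setminus0}\|l\cdot\alpha\|^{-1}
\prod_i(1+|l_i|)^{-1-\varepsilon}<\infty\qquad\text{for all }\varepsilon>0,
\end{equation}
where $\|\cdot\|$ is the distance to $\Z$. Almost every $\alpha$ works: after
raising each term to the power $(1+\varepsilon/2)^{-1}<1$, the sum is
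integrable over $\T^m$. Such an $\alpha$ is Diophantine.

Choose even integers $j_1,\dots,j_m\geq4$ with $\sum1/j_i=14$: start with $56$
copies of $4$, and repeatedly replace some $j$ by two copies of $2j$. The
numbers $\kappa_i:=1/(5j_i)$ satisfy
\[
\kappa_i\leq\tfrac1{20},\qquad\textstyle\sum_i\kappa_i=\frac{14}5.
\]
Let $U,Q:\T^m\to[0,\frac12]$ be smooth, vanish only at $0$, and satisfy
\begin{equation}\label{eq:UQ}
U(\theta)=\sum_i\theta_i^{4j_i},\qquad Q(\theta)=\sum_i\theta_i^{5j_i}
\end{equation}
near $0$. If $\theta_i$ has weight $\kappa_i$, these polynomials have degrees
$4/5$ and $1$. Thus $U\asymp Q^{4/5}$, and $\{Q\leq\lambda\}$ has volume
$\asymp\lambda^{14/5}$ for $\lambda\leq1$.

Our phase space $\mathcal M$ is the cotangent bundle of the torus
\[
(\R\times\T^m)\big/\,(\xi+6,\theta)\sim(\xi,\theta+\alpha),
\]
with momenta $(\eta,I)$. We work in the fundamental domain $|\xi|\leq3$, whose
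ends are glued by $R(\theta,I):=(\theta+\alpha,I)$. Hamilton's equations are
$(\dot\xi,\dot\theta)=\partial_{(\eta,I)}H$ and
$(\dot\eta,\dot I)=-\partial_{(\xi,\theta)}H$.

Fix an even smooth $\phi:\R\to[0,1]$, supported in $[-2,2]$, with
$\phi^{-1}(1)=[-1,1]$. Fix an odd smooth function $v$, supported in
$[-\frac34,\frac34]$, with $v(\xi)=\xi$ for $|\xi|\leq\frac12$. Set
\begin{gather*}
P(\eta,\theta):=\eta^5+\eta U(\theta),\qquad
V_*(\xi):=\sgn(\xi)\exp(-1/|\xi|),\\
h:=\phi(\xi)\,(P+V_*)+(1-\phi(\xi))\,\eta.
\end{gather*}
The function $h$ is odd in $(\xi,\eta)$ and equals $\eta$ for $|\xi|\geq2$.
Moreover
\begin{equation}\label{eq:monotone}
\partial_\eta h\geq0,\quad\text{with equality only if }
|\xi|\leq1,\ \eta=0,\ \theta=0.
\end{equation}

A \emph{potential} is a smooth function $w(\xi,\theta,I,E)$ vanishing near
$\xi=\pm3$. The \emph{orbits of $h+w$ at energy $E$} are the orbits of the
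Hamiltonian $h+w(\cdot,E)$ on its level $E$. If $|\partial_Ew|\leq\frac12$,
the equation $h+w(\cdot,H_w)=H_w$ defines a smooth function $H_w$ on
$\mathcal M$. Up to a positive time change, its orbits on the level $E$ are
the orbits of $h+w$ at energy $E$.

\subsection{Two integrals}
Let $g(y,\theta)$ be the solution $\eta$ of $P(\eta,\theta)=y$. The exponents
were chosen for the following lemma, in which $U$ and $Q$ are the polynomials
\eqref{eq:UQ} on $\R^m$.

\begin{lem}\label{lem:integrals}
Let
\[
g_0(y):=\int_{\R^m}\phi(Q)\,g\ud\theta,\qquad
g_1(y):=\int_{\R^m}\phi(Q)\,Q\,\partial_yg\ud\theta .
\]
Then $g_0$ is smooth, and $g_1-\sigma|y|^3/12$ is smooth for a constant
$\sigma\neq0$.
\end{lem}

\begin{proof}
Give $y$ weight $1$. Then $g$ is homogeneous of degree $1/5$, odd in $y$, and
smooth away from $(y,\theta)=0$. Both $\partial_y^2g$ and $Q\partial_y^3g$ are
$O(Q^{-9/5})$, which is locally integrable. Hence $g_0$ and $g_1$ are $C^2$.

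For large $U$ we have $g=y/U-y^5/U^6+\cdots$. So for $j\geq2$ the derivatives
$\partial_y^jg$ are $O(Q^{-24/5})$ at infinity, locally uniformly in $y$. It
follows that, for $y\neq0$, the functions $g_0'''$ and $g_1'''$ differ from
\[
\int_{\R^m}\partial_y^3g\ud\theta\qquad\text{and}\qquad
\int_{\R^m}Q\,\partial_y^4g\ud\theta
\]
by functions that are smooth on $\R$. Both integrands have degree $-14/5$. The
first integral is even in $y$, hence constant. The second is odd, hence equal
to $\frac\sigma2\sgn y$ for some $\sigma$.

It remains to see that $\sigma\neq0$. View $g$ as a function of $y>0$ and
$U>0$. Let $0<p<1$ and $p':=(4p+1)/5$. Integrating by parts gives
\[
\int_0^\infty U^{p-1}g\ud U
=\frac1p\int_0^{y^{1/5}}\Big(\frac{y-\eta^5}\eta\Big)^p\ud\eta
=\frac{\Gamma(p)\,\Gamma(\frac{1-p}5)}{5\,\Gamma(p'+1)}\,y^{p'}.
\]
Therefore
\[
\int_0^\infty U^{p-1}\partial_y^4g(1,U)\ud U
=\frac{\Gamma(p)\,\Gamma(\frac{1-p}5)}{5\,\Gamma(p'-3)},
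\]
and this extends analytically to $0<\operatorname{Re}p<6$. By homogeneity, $U$
pushes $Q\ud\theta$ forward to a positive multiple of $U^{15/4}\ud U$. Taking
$p=19/4$, so that $p'=4$, we find that $\sigma$ is a positive multiple of
$\Gamma(19/4)\Gamma(-3/4)\neq0$.
\end{proof}

By rescaling the cutoff, we deduce that
$\bar g(y):=\int_{\T^m}g(y,\theta)\ud\theta$ is smooth.

\section{Transition maps}\label{se:transition}

\subsection{Symbols}
Until the end of Section~\ref{se:interpolation}, an integer $N\geq2$ is fixed
and $n$ is a large integer. We set
\begin{gather*}
\delta:=2^{-n},\qquad e=e_{n,N}:=\delta^{1/(100N)},\qquad
r:=(\delta^2+E^2)^{1/2},\qquad\varrho:=(r^2+Q^2)^{1/2},\\
w^\flat=w_{n,N}:=\delta\,\phi(Q/e^2)\,\phi(E/e^2)\,v(\xi).
\end{gather*}
The energy is restricted to $|E|\leq E_0$, for a small constant $E_0$. We write
$X\lesssim X'$ if $X\leq C_\varepsilon\delta^{-\varepsilon}X'$ for every
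$\varepsilon>0$. Constants may depend on $N$ and on orders of differentiation,
but never on $n$. Thus powers of $n$ are $\lesssim1$, whereas a quantity that
is $\lesssim$ a positive power of $e$ tends to $0$ exponentially in $n$.

For a positive function $a$, we write $f\in\Sy(a)$ if
\[
|\partial_E^j\partial_\theta^l\partial^*f|\lesssim a\,\varrho^{-j-\kappa\cdot l}
\]
for all $j$, $l$ and $\partial^*$. Here $\partial^*$ is any derivative in $I$
and in the real variables $\xi$, $s$, $\tau$, when they occur. In other words,
all derivatives are $\lesssim a$ in local coordinates rescaled by
$\varrho^{\kappa_i}$ in $\theta_i$ and by $\varrho$ in $E$, so the usual rules
of calculus apply. For functions of $(I,E)$ alone, $\Sy_0(a)$ is defined in the
same way with $r$ in place of $\varrho$. Since
$\int\varrho^{-19/5-j}\ud\theta\leq Cr^{-1-j}$, for any number $B$ we have
\begin{equation}\label{eq:average}
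f(\theta,I,E)\in\Sy(B\varrho^{1/5})\quad\Longrightarrow\quad
\partial_E^4\int_{\T^m}f\ud\theta\in\Sy_0(B/r).
\end{equation}
Families in a parameter $t$ will be continuous and piecewise smooth. A family
$f_t\in\Sy(a)$ has \emph{rate} $A$ if also $\partial_tf_t\in\Sy(Aa)$.

A potential is \emph{admissible} if it is supported in $|\xi|\leq\frac34$ and
has the form
\[
w=\gamma(I)v(\xi)+w',\qquad
\delta/2\leq\gamma\leq\delta,\quad\gamma\in\Sy(\delta),\quad
w'\in\Sy(\delta^{1/12}\varrho).
\]
This is a convex condition, and it implies $w\in\Sy(\varrho)$. A family of
admissible potentials has rate $A$ if $\partial_tw\in\Sy(A\varrho)$. We only
use $A=\delta/\varrho$ and numbers $A\leq\delta^{1/12}$. The potential
$w^\flat$ is admissible, since $w^\flat-\delta v$ lies in $\Sy(\delta)$ and
vanishes for $\varrho\leq e^2$.

On $[-1,1]$ we have $V_*'=|V_*|\log^2|V_*|$ and
$|V_*^{(j)}|\lesssim|V_*|+\delta$. Hence $V:=V_*+\gamma v$ satisfies there
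\begin{equation}\label{eq:V}
\partial_\xi V\geq c\,(|V|+\delta),\qquad|\partial^*V|\lesssim|V|+\delta .
\end{equation}

\subsection{The equations of motion}
Because $\dot\xi$ can vanish, we replace $\xi$ by another parameter along the
orbits. By the \emph{frozen flow} we mean the flow of $h+w$ in the
$(\xi,\eta)$-plane, with $(\theta,I)$ held fixed.

\begin{lem}\label{lem:clock}
Let $w$ be admissible. The part $|\xi|\leq2$ of the level $\{h+w=E\}$ has
smooth coordinates $(s,\theta,I)$, with $s\in[-2,2]$ increasing along both the
flow and the frozen flow. Let $T$ and $T^0$ denote $1/\dot s$ for these two
flows. Then
\begin{gather*}
\xi\in\Sy(1),\qquad T^0\in\Sy(\varrho^{-4/5}),\qquad
T-T^0\in\Sy(\varrho^{-4/5+3/20}),\\
\frac{\mathrm d\theta}{\mathrm ds}\in\Sy(\varrho^{1/5}),\qquad
\frac{\mathrm dI_i}{\mathrm ds}\in\Sy(\varrho^{1/5-\kappa_i}).
\end{gather*}
If $w$ varies with rate $A$, so do these five quantities.
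\end{lem}

\begin{proof}
For $|\xi|\geq1$ take $s=\xi$. There $w=0$, and $\partial_\eta h$ is bounded
below on the levels $|E|\leq E_0$ by \eqref{eq:monotone}. All quantities are
fixed smooth functions, and $\mathrm dI_i/\mathrm ds$ is a smooth multiple of
$\partial_{\theta_i}U\in\Sy(\varrho^{4/5-\kappa_i})$. So the estimates hold.

For $|\xi|\leq1$ take
\[
s:=\xi-\zeta,\qquad
\zeta:=n^{-3}\,\frac\eta{r^{1/5}}\,\phi\Big(\frac\eta{r^{1/5}}\Big)
\phi\Big(\frac Qr\Big).
\]
Let $\hat\varrho:=\varrho+|\eta|^5$. On the level set,
$|V_*(\xi)|\leq C\hat\varrho$. On the support of $\zeta$ we have
$\hat\varrho\asymp r$. Hence $\zeta$ vanishes on the level set near $|\xi|=1$
if $E_0$ is small, and the two definitions of $s$ match.

Let $F$ be $h+w-E$, expressed in the variables $(s,\eta,\theta,I,E)$. We claim
that, on $\{F=0\}$,
\begin{equation}\label{eq:transverse}
\partial_\eta F=5\eta^4+U+\partial_\eta\zeta\;\partial_\xi(V+w')
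\geq c\,n^{-3}\hat\varrho^{4/5}.
\end{equation}
Fix a small $c_0>0$. If $|\eta|^5+Q\geq c_0r$, then
$5\eta^4+U\geq c\hat\varrho^{4/5}$, and the last term has modulus at most
$Cn^{-3}r^{-1/5}\cdot n^2r$. If $|\eta|^5+Q\leq c_0r$, then
$\partial_\eta\zeta=n^{-3}r^{-1/5}$ and $|E-V|\leq r/2$. In that case
$|V|+\delta\geq r/2$, so $\partial_\xi(V+w')\geq cr$ by \eqref{eq:V}. This
proves \eqref{eq:transverse}.

Along the frozen flow, $\dot s=\partial_\eta F$. Each planar level curve is a
continuous graph over $\xi$, hence connected, so $s$ parametrizes it. Near a
point of $\{F=0\}$, rescale $\theta$ and $E$ as above, and rescale $\eta$ by
$\hat\varrho^{1/5}$. At that point all derivatives of $F/\hat\varrho$ are
$\lesssim1$, and those of $\partial_tF/\hat\varrho$ are $\lesssim A$. Implicit
differentiation and \eqref{eq:transverse} give, with rate $A$,
\[
\eta\in\Sy(\hat\varrho^{1/5}),\qquad\xi\in\Sy(1),\qquad
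T^0\in\Sy(\hat\varrho^{-4/5}).
\]
Along the full flow, $\dot s=(1-X)/T^0$ with
$X:=T^0\,\partial_\theta\zeta\cdot\partial_Iw\in\Sy(\varrho^{3/20})$. Since
$|\partial_Iw|\lesssim\delta+\delta^{1/12}\varrho$, we also have
$|X|\lesssim\delta^{1/12}$. This gives $T>0$ and the estimate of $T-T^0$. The
last two estimates follow from
\[
\frac{\mathrm d\theta}{\mathrm ds}=T\,\partial_Iw,\qquad
\frac{\mathrm dI}{\mathrm ds}=-T\,(\eta\,\partial_\theta U+\partial_\theta w).
\qedhere
\]
\end{proof}

Let $S[w](\theta,I,E):=\int_{-2}^2\eta\ud\xi$, the integral being taken along
the planar level curve. Let $\bar S[w]:=\int_{\T^m}S[w]\ud\theta$. For
$\theta\neq0$ we have $T^0\ud s=\mathrm d\xi/\partial_\eta h$. Differentiating
$h+w=E$ at fixed $\xi$ therefore gives, for admissible $w_0$ and $w_1$,
\begin{equation}\label{eq:variation}
S[w_1]-S[w_0]=-\int_0^1\!\!\int_{-2}^2(w_1-w_0)\,T^0\ud s\ud\tau,
\end{equation}
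where $\xi$ and $T^0$ are those of $(1-\tau)w_0+\tau w_1$. By continuity this
also holds at $\theta=0$.

The \emph{transition map} $\psi[w]$ at energy $E$ sends the value of
$(\theta,I)$ at $\xi=-2$ to its value at $\xi=2$. We call a function
\emph{$I$-free near $I_0$} if it does not depend on $I$ for
$|I-I_0|\leq e^{1/10}$.

\begin{lem}\label{lem:transition}
Let $w_t$ be an admissible family of rate $A$, supported in
$\{Q+|E|\leq e/2\}$, with $w_0=w^\flat$. Then $\psi[w_t]$ is the time-one map
of a Hamiltonian $K_t(s,\theta,I,E)$ with time $s\in[0,1]$. It is supported in
$0<s<\frac23$, is determined by $w_t$, and has the following properties.
\begin{enumerate}
\item $K_t\in\Sy(\varrho^{1/5})$ with rate $A$, and $K_t=K_0$ where
$\varrho\geq e$.
\item $K_0$ does not depend on $I$ and vanishes at $E=0$.
\item $\Xi_t:=\int_0^1K_t\ud s+S[w_t]$ lies in $\Sy(\varrho^{7/20})$ with rate
$A$. It vanishes for $t=0$ and where $\varrho\geq e$.
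\item If $w_t$ is $I$-free near $I_0$, then $\partial_IK_t$ and $\Xi_t$ vanish
at $I=I_0$.
\end{enumerate}
Moreover, $I$ varies by at most $e^{1/10}$ along any orbit segment of $h+w_t$
contained in $\{|\xi|\leq2,\ Q+|E|\leq e\}$.
\end{lem}

\begin{proof}
Write $S^\flat:=S[w^\flat]$. The map $\psi[w^\flat]$ is
$(\theta,I)\mapsto(\theta,I+\partial_\theta S^\flat)$, the time-one map of
$-S^\flat$. By oddness, $S^\flat=0$ at $E=0$. Also
\[
\partial_\theta S^\flat=\int\frac{\mathrm dI}{\mathrm ds}\ud s,\qquad
\partial_ES^\flat=\int(1-\partial_Ew^\flat)\,T^0\ud s.
\]
Hence $S^\flat\in\Sy(\varrho^{1/5})$ by Lemma~\ref{lem:clock}.

Put $w^\tau:=w^\flat+\tau(w_t-w^\flat)$. By the usual formula for the variation
of a Hamiltonian flow, the isotopy $\tau\mapsto\psi[w^\tau]$ is generated by
\[
K'_\tau(z):=\int_{-2}^2(w_t-w^\flat)\,T\ud s,
\]
where we integrate along the orbit of $h+w^\tau$ that exits at $z=(\theta,I)$.
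Let $K_t$ be the concatenation of $-S^\flat$ and $K'$, with fixed time
reparametrizations. The angle $\theta$ only moves inside the support of
$w^\tau$, so $K'=0$ where $\varrho\geq e$.

Where $\varrho\leq2e$, use rescaled coordinates around $(z,E)$. By
Lemma~\ref{lem:clock}, all derivatives of the vector field
$\mathrm d(\theta,I)/\mathrm ds$ are $\lesssim\varrho^{3/20}$, which tends to
$0$. By Gronwall's lemma the same bounds hold, with rate $A$, for the
displacement from $z$ along the orbit. This gives (1) and the last assertion.
It also shows that replacing the orbit by the constant $z$, and $T$ by $T^0$,
changes $K'_\tau$ by an element of $\Sy(\varrho^{1/5+3/20})$ with rate $A$. By
\eqref{eq:variation}, the expression so obtained has $\tau$-integral
$S^\flat-S[w_t]$. This proves (3). In the situation of (4), the replacement
changes nothing.
\end{proof}

\subsection{The mean action}\label{se:mean}
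Fix $N'\in\{N,N+1\}$ and let $w^\sharp:=w_{n+1,N'}$. For large $n$, its cutoff
scale $e_{n+1,N'}^2$ lies between $e^3$ and $e^{4/3}$. Let $b(I)\in[0,1]$ have
all derivatives $\lesssim1$. The potential
\[
w^0:=(1-b)w^\flat+b\,w^\sharp
\]
is admissible, with $\gamma=\delta(1-b/2)$. Let $V=V_*+\gamma v$ as before.

A \emph{control} is a function $Y(I,E)\in\Sy_0(\delta^{1/12}/r)$ supported in
$|E|\leq2e^3$. It defines the potential
\[
w^Y:=w^0+Y\big(I,V(\xi,I)\big)\,\partial_\xi V(\xi,I)\;
Q\,\phi(Q/e^2)\,\phi(E/e^2).
\]
If $Y\in\Sy_0(A/r)$, then by \eqref{eq:V} \emph{all} derivatives of
$Y(I,V)\partial_\xi V$ in $(\xi,I)$ are $\lesssim A$. This is the purpose of
the flatness of $V_*$. It follows that $w^Y$ is admissible, that
\begin{equation}\label{eq:wsmall}
\|w^Y\|_{C^N}\lesssim\delta^{1/12}e^{-3N},
\end{equation}
and that $Y'-Y\in\Sy_0(A/r)$ implies $w^{Y'}-w^Y\in\Sy(A\varrho)$.

\begin{lem}\label{lem:mean}\leavevmode
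\begin{enumerate}
\item The function $f:=\bar S[w^0]-\bar S[w^\flat]$ satisfies
$\|f\|_{C^N}\lesssim\delta^{1/2}$ and $\partial_E^4f\in\Sy_0(\delta^{1/2}/r)$.
\item Let $Y,Y'$ be controls with $Y'-Y\in\Sy_0(A/r)$. Then, on $|E|\leq2e^3$,
\[
\partial_E^4\big(\bar S[w^{Y'}]-\bar S[w^Y]\big)+\sigma(Y'-Y)\in\Sy_0(Ae/r).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Up to a term independent of $\gamma$, we have
$\bar S[\gamma v]=\int_{-1}^1\bar g(E-V_*-\gamma v)\ud\xi$. Since $\bar g$ is
smooth, all derivatives of $\bar S[\gamma v]-\bar S[\delta v]$ are
$\lesssim\delta$. By \eqref{eq:variation}, the differences
$S[w^0]-S[\gamma v]$ and $S[w^\flat]-S[\delta v]$ lie in
$\Sy(\delta\varrho^{-4/5})$ and vanish for $\varrho<e^3$. Their $C^N$ norms are
thus $\lesssim\delta e^{-3(N+1)}$, and \eqref{eq:average} applies with
$B=\delta e^{-3}$. This proves (1).

For (2), apply \eqref{eq:variation} to $w^Y$ and $w^{Y'}$. In the integrand,
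replace $\xi$ and $T^0$ by those of the potential $\gamma v$. The segment
joining the two potentials has rate $\delta^{1/12}$, so the error lies in
$\Sy(A\delta^{1/12}\varrho^{1/5})$. It is acceptable by \eqref{eq:average}. In
what remains, $T^0\ud s=\partial_yg(E-V,\theta)\ud\xi$. We integrate over
$\theta$, substitute $y=V(\xi,I)$ and use homogeneity. The result is
\[
-\int(Y'-Y)(I,y)\;e^6g_1\Big(\frac{E-y}{e^2}\Big)\ud y .
\]
By Lemma~\ref{lem:integrals}, its fourth derivative in $E$ is $-\sigma(Y'-Y)$
plus a function whose derivatives of order $j$ in $E$ are
$\lesssim Ae^{-2-2j}$. As $r\leq3e^3$, this is $\lesssim Ae\,r^{-1-j}$.
\end{proof}

\section{A normal form with counterterm}\label{se:normal}

\subsection{The cohomological equation}
In this section, functions live on the mapping torus of $R$, that is,
$f(s+1,z)=f(s,Rz)$. They depend on $E$ as a parameter. We put
$\av f:=\int_0^1\int_{\T^m}f\ud\theta\ud s$.

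Let $\lambda\in[\delta,1]$. We write $f=O_\lambda(a)$ if all the quantities
\[
(|E|+\lambda)^j\lambda^{\kappa\cdot l}\,
|\partial_E^j\partial_\theta^l\partial^*f|
\]
are $\lesssim a$. Cut $\T^m$ into boxes with sides comparable to
$\lambda^{\kappa_i}$. We write $f=O^1_\lambda(a)$ if, for each of these
quantities and uniformly in $(s,E)$, the \emph{sum} over all boxes of its
suprema on $\text{box}\times\R^m$ is $\lesssim a$. The following rules come
from the Leibniz and chain rules.
\begin{itemize}
\item We have $O^1_\lambda(a)\subset O_\lambda(a)\subset O_{\lambda'}(a)$ for
$\lambda'\leq\lambda$, and
$O_\lambda(a)O^1_\lambda(a')\subset O^1_\lambda(aa')$. A derivative in
$(\theta,I)$ costs at most a factor $\lambda^{-1/20}$.
\item If $f=O^1_\lambda(a)$, then $\av f=O_\lambda(a\lambda^{14/5})$. In
particular $\av f=O^1_\lambda(a)$.
\item Let $\Psi=O_\lambda(\mu)$ be a displacement of $(\theta,I)$, with
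$\mu\leq\lambda^{1/20}$. Composition with $\id+\Psi$ preserves both classes.
The difference $f\circ(\id+\Psi)-f$ gains a factor $\mu\lambda^{-1/20}$, and a
factor $\mu$ if $f$ does not depend on $\theta$.
\end{itemize}
For localized functions, small divisors cost nothing.

\begin{lem}\label{lem:cohomological}
If $G=O^1_\lambda(a)$ and $\av G=0$, then the solution of $\partial_sf=G$ with
$\av f=0$ is $O_\lambda(a)$.
\end{lem}

\begin{proof}
Up to its mean, $f=u+\int_0^sG$, where $u\circ R-u=\int_0^1G\ud s$. The $l$-th
Fourier coefficient of the right-hand side is
\[
\lesssim a\prod_i\lambda^{\kappa_i}(1+\lambda^{\kappa_i}|l_i|)^{-2}
\leq a\,\delta^{-3\varepsilon}\prod_i(1+|l_i|)^{-1-\varepsilon}
\]
for every $\varepsilon\in(0,1)$. So $|u|\lesssim a$ by \eqref{eq:alpha}. The
equation commutes with differentiation.
\end{proof}

\subsection{The normal form}
Let $p$ be the momentum conjugate to $s$. The Hamiltonian flow $\Fl_f^\tau$ of
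a function $f(s,\theta,I)$ preserves $s$, and acts for each $s$ as a
symplectomorphism in $(\theta,I)$. We normalize the Poisson bracket by
$\partial_\tau(G\circ\Fl_f^\tau)=\{G,f\}\circ\Fl_f^\tau$. If $\partial_sf=G$,
then differentiating $(p+\tau G)\circ\Fl^\tau_f$ gives
\begin{equation}\label{eq:lie}
(p+G)\circ\Fl_f^1=p+\int_0^1\tau\,\{G,f\}\circ\Fl_f^\tau\ud\tau .
\end{equation}
Fix a bump function $\beta(s)$ of integral $1$, supported in $(\frac23,1)$.

\begin{prop}\label{prop:normal}
Let $K_t$, $t\in[0,t_1]$, be as in Lemma~\ref{lem:transition}, with $t_1$
independent of $n$. Assume that the rate is $\delta/\varrho$ for $t\leq1$, and
a number $A=A(t)\leq\delta^{1/12}$ for $t>1$. There are functions
$\Lambda(I,E)$ and $\Er$, and a composition $\Phi$ of maps $\Fl^1_f$, all
determined by $K_t$, such that
\[
(p+K_t-\beta\Lambda)\circ\Phi=p+\Er .
\]
Let $\Phi_s$ denote the action of $\Phi$ on $(\theta,I)$ at time $s$. Then:
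\begin{enumerate}
\item $\|\Er(s,\Phi_1^{-1}(\cdot))\|_{C^N}\lesssim\delta$, with derivatives
taken in $(s,\theta,I,E)$.
\item For $|E|\leq2e$, the maps $\Phi_s$ move $I$ by at most $e^{1/10}$.
\item We have $\Lambda=\av{K_t}$ and $\Er=0$ for $|E|\geq2e$, and at every
$I_0$ near which $K_t$ is $I$-free.
\item $\partial_t\partial_E^4(\Lambda-\av{K_t})$ lies in
$\Sy_0(\delta^{1/12}/r)$ for $t\leq1$, and in $\Sy_0(Ae^{1/20}/r)$ for $t>1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} We remove $K_t$ one scale at a time, starting with the
largest. Set $\nu:=e^{-1/200}$ and $\lambda_k:=e\nu^{-k}$ for
$0\leq k\leq k_*:=200(100N-1)$, so that $\lambda_{k_*}=\delta$. Put
$\phi_{-1}:=1$, $\phi_{k_*}:=0$, and $\phi_k:=\phi(\varrho/\lambda_k)$ for the
other $k$. Then $K_t$ is the sum of the pieces
$K^k:=(\phi_{k-1}-\phi_k)K_t$.

Start with $\Phi=\id$ and $\Lambda=0$. At level $k=0,\dots,k_*$, put
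$G:=K^k\circ\Phi$ and repeat the following step $j_*$ times, where $j_*$
depends only on $N$. Define
\[
\Delta:=\av G,\qquad G':=G-(\beta\Delta)\circ\Phi,\qquad G'':=G'-\av{G'},
\]
and solve $\partial_sf=G''$ with $\av f=0$. Then replace $\Lambda$ by
$\Lambda+\Delta$, $\Phi$ by $\Phi\circ\Fl^1_f$, and $G$ by
\[
G^+:=\av{G'}\circ\Fl_f^1+\int_0^1\tau\,\{G'',f\}\circ\Fl^\tau_f\ud\tau .
\]
By \eqref{eq:lie}, $(p+G')\circ\Fl_f^1=p+G^+$. The last $G$ of each level is
set aside. Let $\Er$ be the sum of these terms, each composed with all later
maps $\Fl^1_f$. Then the required identity holds.

For data independent of $I$, every $\Phi_s$ is a shear that fixes $\theta$, and
the first step of level $k$ gives $\Delta=\av{K^k}$ and $G^+=0$. This applies
to level $0$, which does not depend on $t$. It also applies to all levels when
$t=0$. A level $k\geq1$ changes nothing for $|E|\geq2\lambda_{k-1}$. From now
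on we work at such a level, on $|E|\leq2\lambda_{k-1}$, and we write $O_k$ for
$O_{\lambda_k}$.

\emph{The map $\Phi$ at $t=0$.} Cut the part of $K_0$ treated so far into
$O(n)$ pieces supported in $\varrho\asymp\lambda$, with $\lambda\geq\lambda_k$
dyadic. Each piece is $O^1_\lambda(\lambda^{1/5})$ and vanishes at $E=0$. By
Lemma~\ref{lem:cohomological}, $\Phi$ is the shear generated by a sum of
functions $f_\lambda=O_\lambda(\lambda^{1/5})$ that vanish at $E=0$. For
$\lambda\geq\lambda_{k-1}$, the mean value theorem in $E$ gains a factor
$\lambda_{k-1}/\lambda$ in the class $O_k$. With $D$ denoting the differential
in $(\theta,I)$, we get
\begin{equation}\label{eq:start}
\Phi-\id=O_k(\lambda_{k-1}^{3/20}),\qquad D\Phi=O_k(1)\qquad\text{at }t=0 .
\end{equation}

\emph{The induction.} Let $a_k:=\nu^3\lambda_k^{1/5}$, and define
\[
\begin{array}{c|cccc}
&A_k&\hat A_k&\pi_k&\mu_k\\\hline
t\leq1&\delta/\lambda_k&\delta/\lambda_k&\nu^3\delta\lambda_k^{-17/20}
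&\nu^3\lambda_k^{3/20}\rule{0pt}{15pt}\\[3pt]
t>1&A&A\lambda_k^{-1/20}&\nu^3Ae^{1/10}&\nu^3\lambda_k^{3/20}+\delta^{1/12}
\end{array}
\]
The numbers $\pi_k$ are nondecreasing in $k$, and
\begin{equation}\label{eq:numbers}
\hat A_ka_k\lambda_k^{-1/20}\leq\pi_k\leq\hat A_k\lambda_k^{1/20},\qquad
a_k\lambda_k^{-1/20}\leq\mu_k\leq2\nu^3e^{1/10}\lambda_k^{1/20}.
\end{equation}
Note that $\nu^3e^{1/10}$ is a positive power of $e$. The support of $K^k$
meets $O(\nu^{14/5})$ boxes, so $K^k=O^1_k(a_k)$ and
$\partial_tK^k=O^1_k(A_ka_k)$.

We claim that, throughout level $k$,
\begin{equation}\label{eq:Phi}
D\Phi=O_k(1),\qquad\partial_t\Phi=O_k(\pi_k),\qquad\Phi-\id=O_k(\mu_k).
\end{equation}
The third estimate follows from the second and from \eqref{eq:start}, by
integration in $t$. The first two hold after level $0$, and they pass from one
level to the next. So we only need to check that each step preserves them.

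By \eqref{eq:numbers} and \eqref{eq:Phi}, the first $G$ of the level satisfies
\begin{equation}\label{eq:G}
G=O^1_k(a),\qquad\partial_tG=O^1_k(\hat A_ka_k),
\end{equation}
with $a=a_k$. Assume \eqref{eq:G} for some $a\leq a_k$. Then $\Delta$, $G'$
and $G''$ satisfy the same bounds. By Lemma~\ref{lem:cohomological},
$f=O_k(a)$ and $\partial_tf=O_k(\hat A_ka_k)$. In rescaled coordinates the
vector field of $f$ is $\lesssim a_k\lambda_k^{-1/10}$, which tends to $0$.
Gronwall's lemma gives
\[
\Fl_f^\tau-\id=O_k(a_k\lambda_k^{-1/20}),\qquad
\partial_t\Fl_f^\tau=O_k(\pi_k).
\]
So $\Phi\circ\Fl_f^1$ satisfies \eqref{eq:Phi}, by the chain rule. Next,
$\av{G'}=\av{\beta\Delta-(\beta\Delta)\circ\Phi}$, and $\Delta$ does not depend
on $\theta$. The bracket $\{G'',f\}$ contains one $\theta$-derivative. Hence
both terms of $G^+$ gain a factor $\mu_k$:
\begin{equation}\label{eq:Gplus}
G^+=O^1_k(\mu_ka),\qquad
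\partial_tG^+=O^1_k\big(a_k(\hat A_k\mu_k+\pi_k)\big).
\end{equation}
In particular $G^+$ satisfies \eqref{eq:G} with $\mu_ka$ in place of $a$. The
induction is complete.

\emph{Proof of (1)--(3).} We have $\mu_k\leq e^{1/8}$, which gives (2). The
statement about $|E|\geq2e$ in (3) is clear. Every operation in a step is local
in $I$, up to displacements $\lesssim e^{1/8}$, and the number of steps is
fixed. So the rest of (3) follows from the case of data independent of $I$.
Finally, $\Er=O_{k_*}(e^{j_*/8})$. By \eqref{eq:Phi} and symplecticity, the
derivatives of $\Phi_1^{\pm1}$ up to order $N$ are $\lesssim\delta^{-C(N)}$,
with an exponent independent of $j_*$. So (1) holds for $j_*$ large.

\emph{Proof of (4).} Let $\Lambda^k$ be the sum of the functions $\Delta$ of
level $k$. The first of them is $\av G$, with $G=K^k\circ\Phi$. The vector
field $Z:=(D\Phi)^{-1}\partial_t\Phi$ is divergence free, and it is
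$O_k(\pi_k)$ because $D\Phi$ is symplectic. Thus
$\partial_tG=(\partial_tK^k)\circ\Phi+\operatorname{div}(GZ)$. The
$\theta$-derivatives in the divergence average to zero, so
\[
\partial_t\av{G-K^k}
=\av{(\partial_tK^k)\circ\Phi-\partial_tK^k}+\partial_I\cdot\av{GZ^I},
\]
where $Z^I$ is the $I$-component of $Z$. The later functions $\Delta$ are
estimated by \eqref{eq:Gplus}. Since $\hat A_k\leq A_k\lambda_k^{-1/20}$ and
$a_k\lambda_k^{14/5}=\nu^3\lambda_k^3$, we obtain
\[
\partial_t(\Lambda^k-\av{K^k})=O_k(B_k\lambda_k^3),\qquad
B_k:=\nu^3\big(A_k\mu_k\lambda_k^{-1/20}+\pi_k\big).
\]
As $|E|+\lambda_k\geq r$, the fourth $E$-derivative of this function lies in
$\Sy_0(B_k/r)$. For $t\leq1$ we have
$B_k\leq2\nu^6\delta^{1/10}\leq\delta^{1/12}$. For $t>1$ we have
$B_k\leq3\nu^6Ae^{1/10}\leq Ae^{1/20}$. Summing over $k$ proves (4).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{se:proof}

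\subsection{Interpolation between two plugs}\label{se:interpolation}
We now pass from $w_{n,N}$ to $w_{n+1,N'}$ across the shell
$\A_n:=\{\frac1{n+1}\leq|I|\leq\frac1n\}$ without creating closed orbits.
Return maps are taken on the section $\{\xi=-3\}$.

\begin{prop}\label{prop:shell}
Let $N\geq2$ and $N'\in\{N,N+1\}$. For all large $n$ there are potentials $w$
and $L$, supported in $\{|\xi|<1,\ Q+|E|<e\}$ and in
$\{2<\xi<3,\ |E|\leq2e\}$ respectively, with the following properties.
\begin{enumerate}
\item Their $C^N$ norms are at most $2^{-n/40}$.
\item For $|I|\geq\frac1n-\frac1{5n^2}$, we have $w=w_{n,N}$ and $L=0$. For
$|I|\leq\frac1{n+1}+\frac1{5n^2}$, we have $w=w_{n+1,N'}$, and $L$ depends only
on $(\xi,E)$.
\item At $\theta=0$ we have $w=\gamma(I,E)v(\xi)$, with
$0\leq\gamma\leq2^{-n}$ and $\gamma(I,0)>0$.
\item For $|E|\leq2e$, the return map of $h+w+L$ at energy $E$ is conjugate to
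$R$ by a diffeomorphism that moves $I$ by at most $n^{-3}$. Also, $I$ varies by
at most $n^{-3}$ along orbit segments in $\{|\xi|\leq2,\ Q+|E|\leq e\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $b$ equal to $0$ for $|I|\geq\frac1n-\frac1{4n^2}$ and to $1$ for
$|I|\leq\frac1{n+1}+\frac1{4n^2}$, with derivatives bounded by powers of $n$.
We use the notation of Section~\ref{se:mean}. For a control $Y$, let
$\Lambda^Y$ be the counterterm that Lemma~\ref{lem:transition} and
Proposition~\ref{prop:normal} attach to $w^Y$. Put
$\Lambda^\flat:=-\bar S[w^\flat]$ and $\Lambda^\sharp:=-\bar S[w^\sharp]$,
which depend only on $E$, and set
\[
\mathcal D[Y]:=\partial_E^4\big(\Lambda^Y-(1-b)\Lambda^\flat-b\Lambda^\sharp\big).
\]

We reach $w^Y$ by a piecewise affine path that goes from $w^\flat$ to $w^0$ for
$t\in[0,1]$, and then runs through potentials defined by controls. Along this
path,
\[
\Lambda=-\bar S[w_t]+\int_{\T^m}\Xi_t\ud\theta+(\Lambda-\av{K_t}),
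\]
and the last two terms vanish at $t=0$. We estimate the first term by
Lemma~\ref{lem:mean}, the second by Lemma~\ref{lem:transition}(3) and
\eqref{eq:average}, and the third by Proposition~\ref{prop:normal}(4).
Lemma~\ref{lem:mean}(1) with $b\equiv1$ also bounds
$\Lambda^\sharp-\Lambda^\flat$. We find that
$\mathcal D[0]\in\Sy_0(\delta^{1/12}/r)$. We also find that, if
$Y'-Y\in\Sy_0(A/r)$, then $\mathcal D[Y']-\mathcal D[Y]\in\Sy_0(A/r)$ (for the
first term use \eqref{eq:variation} and \eqref{eq:average}), and
\[
\mathcal D[Y']-\mathcal D[Y]-\sigma(Y'-Y)\in\Sy_0(Ae^{1/20}/r)
\qquad\text{on }|E|\leq2e^3 .
\]

Define $Y_0:=0$ and
\[
Y_{l+1}:=\phi(E/e^3)\,\big(Y_l-\sigma^{-1}\mathcal D[Y_l]\big).
\]
By induction, $Y_{l+1}-Y_l\in\Sy_0(\delta^{1/12}e^{l/20}/r)$. Fix $l$,
depending only on $N$, with $e^{l/20}\leq\delta^{N+2}$. Let $Y:=Y_l$ and
$w:=w^Y$. On $|E|\leq e^3$ we have $\mathcal D[Y]=\sigma(Y_l-Y_{l+1})$, whose
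$C^N$ norm is $\lesssim\delta$. On $|E|\geq e^3$, the $C^N$ norm of
$\mathcal D[Y]$ is $\lesssim\delta^{1/12}e^{-3(N+1)}\leq\delta^{1/30}$.
Integrating four times from $E=2e$, where
$\Lambda^Y=\Lambda^\flat=\Lambda^\sharp$ to infinite order, we get
\begin{equation}\label{eq:Lambdasmall}
\|\Lambda^Y-\Lambda^\flat\|_{C^N}\lesssim\delta^{1/30}.
\end{equation}

Let $\Phi$ and $\Er$ be attached to $w$, and let $\chi$ be the time-one map of
the time-dependent Hamiltonian $\Er$. Proposition~\ref{prop:normal} says that
\[
\Fl^{-1}_{\Lambda^Y}\circ\psi[w]=\Phi_1\circ\chi\circ\Phi_0^{-1}.
\]
On $2\leq\xi\leq3$ we have $h=\eta$, so a potential $L$ acts on $(\theta,I)$ as
a Hamiltonian with time $\xi$. Let $L$ be the concatenation, with fixed time
reparametrizations, of $\Lambda^\flat-\Lambda^Y$ and
$-\Er(1-s,\Phi_1^{-1}(\cdot))$. The first generates $\Fl^{-1}_{\Lambda^Y}$ and
the second generates $\Phi_1\chi^{-1}\Phi_1^{-1}$. Since $R\Phi_1=\Phi_0R$, the
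return map of $h+w+L$ is
\[
R\,\Phi_1\Phi_0^{-1}=\Phi_0R\,\Phi_0^{-1}.
\]
Together with the last assertion of Lemma~\ref{lem:transition}, this gives (4).

Property (1) follows from \eqref{eq:wsmall}, \eqref{eq:Lambdasmall} and
Proposition~\ref{prop:normal}(1). Property (3) holds because $Q(0)=0$. For (2),
we use Lemma~\ref{lem:transition}(4) and Proposition~\ref{prop:normal}(3). They
show that, at distance more than $3e^{1/10}$ from the set of $I$ where a
potential depends on $I$, its counterterm is $-\bar S$ and $\Er=0$. By
induction, all the $Y_l$, $\mathcal D[Y_l]$ and $\Er$ are supported within
$O(e^{1/10})$ of $\{0<b<1\}$, and outside this region $\Lambda^Y$ equals
$\Lambda^\flat$ or $\Lambda^\sharp$. This gives (2) for large $n$.
\end{proof}

\subsection{The limit Hamiltonian}
Choose a large $n_0$ and integers $N_n\geq2$, for $n\geq n_0$, with
$N_{n+1}\in\{N_n,N_n+1\}$ and $N_n\to\infty$. If they grow slowly enough, then
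Proposition~\ref{prop:shell} applies to every triple $(n,N_n,N_{n+1})$, and
$e_n:=e_{n,N_n}\leq n^{-40}$. Call the resulting potentials $w_n$ and $L_n$.
Enlarge $\A_{n_0}$ to $\{|I|\geq\frac1{n_0+1}\}$, and define
\[
W:=w_n\ \text{ for }I\in\A_n,\qquad W:=0\ \text{ for }I=0,\qquad
L:=\sum_{n\geq n_0}L_n .
\]
By (1) and (2), both are $C^\infty$, and $W$ is flat along $I=0$. Within
distance $\frac1{6n^2}$ of $\A_n$, we have $W=w_n$, and $L-L_n$ depends only on
$(\xi,E)$. Let $H:=H_{W+L}$. The origin $x\in\mathcal M$ is a critical point of
$H$.

\begin{lem}\label{lem:limit}
The only complete orbit of $H$ contained in a compact subset of $\{|\xi|<1\}$
is $x$. The flow of $H$ has no other equilibrium and no other periodic orbit.
\end{lem}

\begin{proof}
By \eqref{eq:monotone}, $\dot\xi\geq0$. Consider an orbit on which $\xi$ is
constant. Then $|\xi|\leq1$, $\eta=0$ and $\theta=0$ along it. Since
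$\dot\eta=0$, we have $V_*'(\xi)+\gamma v'(\xi)=0$, with $\gamma$ as in (3).
This forces $\xi=0$ and $\gamma=0$. The energy is then $0$, so $I=0$ by (3),
and the orbit is $x$.

If a complete orbit stays in a compact subset of $\{|\xi|<1\}$, then $\xi$ is
constant on each of its two limit sets. Both are therefore $\{x\}$. By
monotonicity $\xi\equiv0$, and the orbit is $x$.

Now suppose that there is a closed orbit that winds in $\xi$, at energy $E$.
No nonzero multiple of $\alpha$ vanishes in $\T^m$, so $\dot\theta\neq0$ at
some point of the orbit. For some $n$, this point has $I\in\A_n$ and lies in
the support of $w_n$ or of $L_n$. In particular $|E|\leq2e_n$. Let $\Gamma$ be
the orbit of $h+w_n+L_n$ at energy $E$ through the same $(\xi,\theta,I)$. By
(1) and (4), $\Gamma$ is not closed, and on its part in $\{|\xi|\geq2\}$ the
momentum $I$ stays within $4n^{-3}$ of $\A_n$. We reach a contradiction by
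showing that $\Gamma$, with $\eta$ forgotten, is also an orbit of $H$.

This is clear on $\{|\xi|\geq2\}$. By (4), it is also clear on each passage
through $\{|\xi|\leq2\}$ that starts with $Q+|E|\leq e_n$, since such a passage
stays in that region. Any other passage is an orbit of $h$ along which $\theta$
is constant. On it, $I$ varies by at most $CQ^{3/20}$, because
\[
|\partial_{\theta_i}g|=\frac{|\eta\,\partial_{\theta_i}U|}{5\eta^4+U}
\leq CQ^{1/5-\kappa_i}.
\]
Suppose that such a passage meets the support of $W$. Since
$(\theta,E)\neq0$ and $e_l\to0$, this happens at a point with $I\in\A_l$ for
some $l$, and $Q\leq e_l$. So $I$ varies by at most $l^{-3}$ along the passage.
This forces $|l-n|\leq1$, and the point lies within $\frac1{7n^2}$ of $\A_n$.
But near that point $W=w_n=0$. So these passages miss the support of $W$, and
they are orbits of $H$.
\end{proof}

\subsection{Embedding in $\CP^d$}
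\begin{proof}[Proof of Theorem~\ref{thm:main}]
Outside a compact set, $H$ agrees with the Hamiltonian $H^\flat$ defined by the
potential $w_{n_0,N_{n_0}}$. This Hamiltonian does not depend on $I$. As in the
previous proof, its planar level curves contain no equilibrium. So
$\{\xi=-3\}$ is a global section, with coordinates $(E,\theta,I)$. Let
$S(E,\theta):=\int_{-3}^3\eta\ud\xi$. The return time is $\partial_ES>0$.
Using the flow time $t$ as a coordinate, $\mathcal M$ is the quotient of
$T^*(\R\times\T^m)$ by
\[
(t,E,\theta,I)\mapsto
(t-\partial_ES,\ E,\ \theta+\alpha,\ I+\partial_\theta S).
\]

Let $\bar S(E)$ be the mean of $S$ in $\theta$; it is a diffeomorphism of $\R$.
Since $\alpha$ is Diophantine, the equation
$u(E,\theta+\alpha)-u(E,\theta)=S-\bar S$ has a smooth solution. Conjugating by
the time-one map of $u$ replaces $S$ by $\bar S$. We can then take
$t/\bar S'(E)$ and $\theta+\alpha t/\bar S'(E)$ as angles. This identifies
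$\mathcal M$ symplectically with $\T^d\times\R^d\ni(\vartheta,J)$, in such a
way that $\bar S\circ H^\flat=\hat\alpha\cdot J$, where
$\hat\alpha:=(1,\alpha)$. The function $G:=\bar S\circ H$ has the same orbits
as $H$, and it equals $\hat\alpha\cdot J$ outside a compact set.

The open orbit of the standard torus action on $\CP^d$ is the product of $\T^d$
with an open simplex. Pick $J_0$ in this simplex. For $\varepsilon>0$, the
function
\[
\hat\alpha\cdot J_0+\varepsilon\,G\big(\vartheta,(J-J_0)/\varepsilon\big)
\]
has a flow conjugate to that of $G$. If $\varepsilon$ is small, it equals
$\hat\alpha\cdot J$ unless $J$ lies in a small ball around $J_0$. Modify the
smooth function $\hat\alpha\cdot J$ on $\CP^d$ in this way over $k$ disjoint
balls. Then multiply it by a constant $c>0$ such that $1$ and the entries of
$c\hat\alpha$ are rationally independent.

On the complement of the open orbit, the time-one map is a rotation whose only
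periodic points are the $d+1$ coordinate points. In the open orbit, by
Lemma~\ref{lem:limit}, its only periodic points are the $k$ copies of $x$. If a
complete orbit of the time-one map stays very close to one of these copies, so
does the flow line through it. By Lemma~\ref{lem:limit} again, the copies of
$x$ are isolated as invariant sets.
\end{proof}

\section{Crossing energy and invariant continua}\label{se:crossing}

\subsection{Crossing energy}
Let $M$, $\varphi$ and $x$ be as in Theorem~\ref{thm:continuum}. Fix a
$1$-periodic Hamiltonian generating $\varphi$ and a compatible almost complex
structure. The Floer complex of $\varphi^k$ is defined with a small generic
$k$-periodic perturbation of these data. We call \emph{$x$-orbits} the orbits
into which the $k$-th iterate of $x$ splits.

The next lemma is a variant of the crossing energy theorem of
\cite{GG14,GG18}. Its proof is the pseudo-orbit argument of
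Çineli-Ginzburg-Gürel, as described in the introduction of \cite{CGGM}, applied
to a half-cylinder instead of a single loop.

\begin{lem}\label{lem:crossing}
Let $B$ be a closed ball centered at $x$. Assume that no compact connected
invariant subset of $B$ contains $x$ and meets $\partial B$. Then there is
$c>0$ with the following property. For every $k$ and every sufficiently small
perturbation, a Floer cylinder $u:\R\times\R/k\Z\to M$ of energy less than $c$
with one end at an $x$-orbit satisfies $u(\R\times\Z)\subset B$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_j$ whose energies and perturbations tend
to $0$, and whose given end is within $1/j$ of $x$ at integer times. By the
mean value inequality \cite[\S1.5]{Sal99}, $\sup|\partial_su_j|\to0$. So the
distance from $u_j(s,l+1)$ to $\varphi(u_j(s,l))$ tends to $0$, uniformly in
$s\in\R$ and $l\in\Z$.

Follow all the paths $s\mapsto u_j(s,l)$ from the given end, up to the first
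$s$ at which one of them hits $\partial B$. Together with the closed ball of
radius $1/j$ around $x$, they form a continuum in $B$. A Hausdorff limit of
these continua is connected, contains $x$, meets $\partial B$, and is invariant
under $\varphi^{\pm1}$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:continuum}}
We recall the chain-level action of quantum cohomology on the Floer complex
\cite{Flo89,LO96,PSS96}; see also \cite[\S2.3]{GG14}. For a generic cycle $A$,
the chain map $\Phi_A$ counts Floer cylinders with $u(0,0)\in A$. Let $A_i$ and
$B_i$ be transverse cycles dual to $a_i$ and $b_i$. We may take these classes
homogeneous, with $\deg a_i+\deg b_i=\deg q\geq2$. Since
$\sum a_i\smile b_i=0$, the cycle $\sum A_i\cap B_i$ bounds a chain $Z$ of
positive codimension. The module property then reads
\begin{equation}\label{eq:module}
\sum_i\Phi_{A_i}\Phi_{B_i}-q\,\id=\partial\Theta+\Theta\partial .
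\end{equation}
The homotopy $\Theta$ counts, with signs, cylinders with $u(0,0)\in Z$, and
pairs $(u,\rho)$ with $\rho>0$, $u(0,0)\in B_i$ and $u(\rho,0)\in A_i$. The
term $q\,\id$ comes from spheres bubbling off constant cylinders as
$\rho\to0$.

All these chains have positive codimension, so we can choose them to miss $x$.
Let $B$ be a closed ball centered at $x$ that misses them and contains no other
periodic point. Suppose that the theorem fails for $B$, and let $c$ be given by
Lemma~\ref{lem:crossing}. We may assume $c<\lambda$, where
$\omega(\pi_2(M))=\lambda\Z$.

Choose $k_0$ such that $\varphi^{k_0}$ fixes all periodic points, and such that
each $k_0$-periodic orbit either is contractible or has no contractible
iterate. By Dirichlet's theorem, there is a multiple $k$ of $k_0$ for which
every contractible $k$-periodic orbit has a capping with action in
$(-c/4,c/4)$. This persists under small perturbations. In the basis given by
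these cappings, a cylinder counted with weight $q^j$ has energy within $c/2$ of
$j\lambda$. So all our operators are matrices over $\K[q]$, and their constant
terms count cylinders of energy less than $c$.

Split the basis into the $x$-orbits and the rest, and denote by a superscript
$x$ the diagonal block of the $x$-orbits. By Lemma~\ref{lem:crossing}, the
off-diagonal blocks of $\partial$ are divisible by $q$. Since the chains miss
$B$, the lemma also shows that the entire rows and columns of $\Phi_{A_i}$,
$\Phi_{B_i}$ and $\Theta$ indexed by $x$-orbits are divisible by $q$. Write
$\partial^x=\partial_0+O(q)$ and $\Theta^x=q\Theta_1+O(q^2)$. Then
$(\Phi_{A_i}\Phi_{B_i})^x=O(q^2)$, and the coefficient of $q$ in the $x$-block
of \eqref{eq:module} is
\[
-\id=\partial_0\Theta_1+\Theta_1\partial_0 .
\]

The operator $\partial_0$ counts cylinders between $x$-orbits whose energy
tends to $0$ with the perturbation. It is thus the differential of the local
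Floer complex of the $k$-th iterate of $x$. This complex is therefore acyclic,
which contradicts visibility.\qed

\subsection{Corollaries}
Grassmannians are simply connected. A hyperbolic fixed point is isolated as an
invariant set, and all its iterates are nondegenerate, hence visible. So
Theorem~\ref{thm:continuum} gives Corollary~\ref{cor:hyperbolic}. All iterates
of all fixed points of a pseudo-rotation of $\CP^d$ are visible, by
Lyusternik-Schnirelmann theory \cite{GG18}; see also
\cite[proof of Corollary~1.3]{All20}. This gives
Corollary~\ref{cor:pseudorotation}.

\end{document}
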